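\documentclass[12pt]{amsart}
\usepackage{amsmath,amssymb,amsthm}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{proposition}[theorem]{Proposition}
\numberwithin{equation}{section}

\newcommand{\bbC}{\mathbb{C}}
\newcommand{\bbD}{\mathbb{D}}
\newcommand{\bbR}{\mathbb{R}}
\newcommand{\bbT}{\mathbb{T}}
\newcommand{\barg}{\overline{G}}
\newcommand{\cpct}{\operatorname{cap}}
\newcommand{\mcw}{\mathcal{W}}
\newcommand{\mcv}{\mathcal{V}}
\newcommand{\mcd}{\mathcal{D}}

\begin{document}

\title[Bergman polynomials on archipelagos]{Strong Asymptotics of Bergman Polynomials on Archipelagos with Rough Boundary}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
Let $G$ be a finite union of Jordan regions with disjoint closures. We find the asymptotics of the polynomials orthogonal with respect to area on $G$, and of their norms, in terms of extremal problems of Widom's type. For a general set with several components, only two-sided bounds were known, even when the boundary is analytic. Our hypotheses allow corners, cusps, and some non-rectifiable curves. A sufficient condition is that $\log^+\log^+$ of the density of exterior harmonic measure with respect to interior harmonic measure be integrable, and no smaller power of this function suffices. In particular, Carleman's formula can fail for a piecewise smooth Jordan curve. We also determine exactly which quasidisks satisfy Carleman's formula.
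\end{abstract}

\maketitle

\section{Introduction}\label{intro}

\subsection{Background}\label{background}

Let $G_1,\ldots,G_m$ be bounded Jordan regions with pairwise disjoint closures, and write $\Gamma_j=\partial G_j$. Following \cite{GPSS}, we call $G=G_1\cup\cdots\cup G_m$ an \textit{archipelago}. Its $n$th monic \textit{Bergman polynomial} $P_n$ minimizes
\[
\|P\|_G^2=\int_G|P|^2\,dA
\]
among monic polynomials of degree $n$. Equivalently, $P_n$ is orthogonal in $L^2(G)$ to all polynomials of lower degree. Throughout the paper, $N=n+1$.

Let $\Omega=\overline{\bbC}\setminus\barg$, let $g$ be its Green function with pole at infinity, and let $\omega$ be the equilibrium measure of $\barg$. We put $\Phi=e^{g+i\tilde g}$, with $\Phi(z)\sim z/\cpct(\barg)$ at infinity. If $m=1$, this is the exterior conformal map. If $m>1$, it is multivalued. The subject begins with the following result.

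\begin{theorem}\label{carleman}\cite{Carleman}
If $m=1$ and $\Gamma_1$ is analytic, then
\begin{align}\label{carl}
\lim_{n\to\infty}\frac{N}{\pi}\,\frac{\|P_n\|_G^2}{\cpct(\barg)^{2N}}=1,
\end{align}
and $P_n/(\cpct(\barg)^N\Phi^n\Phi')\to1$ uniformly on compact subsets of $\Omega$.
\end{theorem}

For one region, Suetin \cite{Suetin} extended this to curves of class $C^{1,\alpha}$ with $\alpha>1/2$, and Stylianopoulos \cite{Sty} extended it to piecewise analytic curves without cusps. Beckermann and Stylianopoulos \cite{BS} treated quasidisks, for which they showed that the error in (\ref{carl}) is comparable to the squared norm of a column of the Grunsky matrix. Each of these results requires the boundary to be a quasicircle, which excludes cusps.

Much less is known when $m>1$. Widom \cite{Widom} found the asymptotics of polynomials orthogonal with respect to \textit{arc length} on a system of smooth curves. The problem for \textit{area} was taken up by Gustafsson, Putinar, Saff, and Stylianopoulos \cite{GPSS}. They proved that the quotient in (\ref{carl}) stays between two positive constants if the curves are smooth enough, and they computed its asymptotics for one family of lemniscates. To our knowledge, the analog of Theorem \ref{carleman} for a general archipelago has remained open, even for analytic curves. We prove it here, under hypotheses that are weaker than the known ones already when $m=1$.

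The answer involves Widom's constant
\[
\mcw_N=\inf\left\{\int|h|^2d\omega:\ h(\infty)=1,\ h\Phi^{-N}\mbox{ is single valued}\right\},
\]
where $h$ ranges over the multivalued functions of the Hardy class $H^2$ on $\Omega$ (see Section \ref{tools}). The sequence $\mcw_N$ is almost periodic and at least $1$, and it is identically $1$ when $m=1$. One half of the asymptotic formula is an inequality that needs no hypothesis.

\begin{theorem}\label{upper}
For every archipelago and every $n\geq0$,
\[
\frac{N}{\pi}\,\frac{\|P_n\|_G^2}{\cpct(\barg)^{2N}}\leq\frac{1}{\mcw_N}.
\]
\end{theorem}

For $m=1$ this is a known consequence of the area theorem (see \cite{Sty}). The other half depends on the boundary through its conformal welding. Fix $j$ and a point $a_j\in G_j$. Let $\psi_j$ map $\{|w|>1\}$ conformally onto the exterior of $\Gamma_j$ with $\psi_j(\infty)=\infty$, and let $\varphi_j$ map $G_j$ conformally onto $\bbD$ with $\varphi_j(a_j)=0$. Both maps extend to homeomorphisms of the closures, so
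\[
e^{i\beta(\theta)}=\varphi_j(\psi_j(e^{i\theta}))
\]
defines a continuous and strictly increasing function $\beta=\beta_j$. We also regard $\beta$ as a measure on $\bbT=\bbR/2\pi\mathbb{Z}$. Up to a factor of $2\pi$, the measures $d\theta$ and $d\beta$ are the exterior and interior harmonic measures of $\Gamma_j$. Let $I(\theta,t)$ be the arc $[\theta-t,\theta+t]$, understood to be all of $\bbT$ if $t\geq\pi$, and define
\[
\kappa(\theta)=1+\sup_{t>0}\log\frac{\beta(I(\theta,2t))}{\beta(I(\theta,t))},\qquad
\rho(\theta,t)=\frac{\beta(\theta+t)-\beta(\theta)}{\beta(\theta)-\beta(\theta-t)}.
\]
We call $\Gamma_j$ a \textit{Szeg\H{o} curve} if
\begin{align}\label{szego}
\int_0^{2\pi}\log\kappa(\theta)\,d\theta<\infty.
\end{align}
We call it \textit{symmetric in measure} if $\rho(\cdot,t)\to1$ in Lebesgue measure as $t\to0^+$. Our main result is the following.

\begin{theorem}\label{main}
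Let $G$ be an archipelago bounded by Szeg\H{o} curves.
\begin{enumerate}
\item There is a constant $c>0$ such that $N\|P_n\|_G^2\geq c\cpct(\barg)^{2N}$ for all $n$.
\item If each curve is also symmetric in measure, then
\begin{align}\label{formula}
\lim_{n\to\infty}\frac{N\mcw_N}{\pi}\,\frac{\|P_n\|_G^2}{\cpct(\barg)^{2N}}=1.
\end{align}
\end{enumerate}
\end{theorem}

\noindent\textit{Remark.} For one region, the papers cited above also give rates of convergence. We obtain no rate, and we claim no novelty for a single rectifiable quasidisk, where the method of \cite{BS} applies.

\vspace{2mm}

The hypotheses are imposed on each curve separately, so curves from the first three examples below may be combined freely.

\vspace{2mm}

\noindent\textbf{Example.} The welding of a quasicircle is quasisymmetric, so $\kappa$ is bounded and part (1) applies. If the quasicircle is rectifiable, then $0<\beta'<\infty$ almost everywhere by the theorem of F. and M. Riesz, and part (2) applies as well. This covers all $C^1$ curves and all Lipschitz curves.

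\vspace{2mm}

\noindent\textbf{Example.} If a quasicircle is asymptotically conformal, then $\rho(\cdot,t)\to1$ uniformly \cite{GS}, so part (2) applies. Such a curve need not be rectifiable.

\vspace{2mm}

\noindent\textbf{Example.} Both hypotheses hold if $\beta'>0$ almost everywhere and
\begin{align}\label{loglog}
\int_0^{2\pi}\log^+\log^+\frac{1}{\beta'(\theta)}\,d\theta<\infty.
\end{align}
This includes every piecewise analytic Jordan curve, whatever its corners and cusps (see Proposition \ref{entropy} and Corollary \ref{cusps}).

\vspace{2mm}

\noindent\textbf{Example.} Let $G=\{z:|z^m-1|<r^m\}$ with $0<r<1$, and write $N=km-\ell$ with $0\leq\ell<m$. Rotational symmetry reduces Widom's problem to Szeg\H{o}'s problem on a circle and gives $\mcw_N=r^{-2\ell}$. Thus (\ref{formula}) contains the asymptotics found for these sets in \cite{GPSS}.

\vspace{2mm}

We will also prove the following.
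\begin{enumerate}
\item The polynomials themselves have strong asymptotics in $\Omega$ (Theorem \ref{strongthm}).
\item A quasidisk satisfies (\ref{carl}) if and only if its boundary is symmetric in measure (Theorem \ref{iff}).
\item The region $\{x+iy:0<x<1,\ |y|<\exp(-x^{-\alpha})\}$ satisfies (\ref{carl}) if $\alpha<1/2$ and violates it if $\alpha>1/2$. The integrand in (\ref{loglog}) cannot be replaced by its $p$th power for any $p<1$ (Proposition \ref{thin}).
\end{enumerate}
The last item contrasts with the supremum norm, for which the leading asymptotics hold on every piecewise Dini-smooth Jordan curve \cite{MRW}.

\subsection{Tools and Methods}\label{tools}

Our method comes from Simanek's work \cite{Simanek} on a single analytic region. There the measure is decomposed into a one-parameter family of measures on level curves of $\Phi$. Subharmonicity gives Szeg\H{o}'s inequality on each curve, and integration in the parameter gives the sharp constant. Near equality then forces strong asymptotics. The level curves used in \cite{Simanek} lie inside $G$, and they exist because $\Phi$ continues analytically across the boundary.

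We have no such curves, and we replace them in two ways. For the upper bound, we use subharmonicity on the \textit{exterior} level curves, applied to the Cauchy transform of $\overline{P_n}$. For the lower bound, we use Douglas' formula \cite{Douglas}: if $Q$ is a polynomial and $q(\theta)=Q(\psi_j(e^{i\theta}))$, then
\begin{align}\label{douglas}
4\pi\int_{G_j}|Q'|^2dA=\int_{\bbT}\int_{\bbT}\frac{|q(x)-q(y)|^2}{|e^{i\beta(x)}-e^{i\beta(y)}|^2}\,d\beta(x)\,d\beta(y).
\end{align}
This decomposes the area integral into a family of boundary integrals indexed by $\tau=x-y$. For each $\tau$, the difference $q(\theta+\tau)-q(\theta)$ extends holomorphically to the \textit{exterior} of the circle, where subharmonicity is available. The role of the radial moments in \cite{Simanek} is played by the integral
\begin{align}\label{moment}
\int_{\bbR}\frac{|e^{is\lambda}-1|^2}{s^2}\,ds=2\pi\lambda,\qquad\lambda>0.
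\end{align}

We now fix notation. All statements are invariant under dilation, so outside the appendix we assume $\cpct(\barg)=1$. The letters $c$ and $C$ denote positive constants that may depend on $G$ but not on $n$.

By reflection, $g\circ\psi_j$ is harmonic near the unit circle. Hence
\[
\lambda_j(w)=w\,\frac{d}{dw}\log\Phi(\psi_j(w))
\]
is holomorphic near the circle, and it is positive on the circle by Hopf's lemma. Fix $r_0>1$ so that each $\psi_j$ maps $\{1<|w|<r_0\}$ into $\Omega$ and each $\lambda_j$ has no zeros there. In the coordinate $w=e^{i\theta}$, we have $d\omega=\lambda_j\,d\theta/2\pi$ on $\Gamma_j$. Let $L_t=\{g=t\}$, and let $d\omega_t=d\tilde g/2\pi$ be the harmonic measure of $\{g>t\}$ at infinity. For small $t$, the part of $L_t$ near $\Gamma_j$ is a graph over $\theta=\arg w$ on which $|w|-1$ is comparable to $t$ and $d\omega_t$ is comparable to $d\theta$.

The following formalism is Widom's \cite{Widom}. A multivalued meromorphic function on $\Omega$ has \textit{character} $\chi$ if continuation along each loop $\gamma$ multiplies it by the unimodular number $\chi(\gamma)$. The characters form a compact torus. We write $\chi_0$ for the character of $\Phi$, and we normalize functions on a fixed branch at infinity. If $|f|^2$ has a harmonic majorant near $\partial\Omega$, then each $f\circ\psi_j$ has boundary values in the $L^2$ sense, and we put $\|f\|^2=\int|f|^2d\omega$. Otherwise we put $\|f\|=\infty$. The majorant exists exactly when the functions $f\circ\psi_j$ have bounded $L^2$ means on circles $|w|=r$ as $r\to1$ (see \cite[Chapter 10]{Duren}). Define
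\begin{align*}
\mcw(\chi)&=\inf\{\|h\|^2:\ h\mbox{ holomorphic with character }\chi,\ h(\infty)=1\},\\
\mcv(\chi)&=\inf\{\|f\|^2:\ f\Phi'\mbox{ holomorphic, }f\mbox{ with character }\bar\chi,\ f(\infty)=1\}.
\end{align*}
Thus $\mcw_N=\mcw(\chi_0^N)$, and $\mcw\geq1$ by subharmonicity. In the second problem, $f$ may have poles at the finitely many critical points of $g$.

If $f$ and $h$ are admissible, then $fh\,d\Phi/\Phi$ is single valued, and its only pole is a simple one at infinity. The residue theorem gives $\int fh\,d\omega=1$, so the Cauchy--Schwarz inequality yields
\begin{align}\label{dual}
\mcv(\chi)\,\mcw(\chi)\geq1.
\end{align}

Every character is that of a function $B=\prod_j(z-a_j)^{\gamma_j}$ with real exponents satisfying $\sum\gamma_j=0$. Such a function has $B(\infty)=1$ and $|\log|B||\leq C\max|\gamma_j|$ on $\Omega$, and characters near the trivial one arise from small exponents. Multiplication by these functions shows that $\mcw$ and $\mcv$ are finite and continuous. The admissible $f$ of finite norm form a closed convex subset of a Hilbert space, so there is a unique minimizer $f_\chi$, and every minimizing sequence converges to it. Using the multipliers $B$ once more, we see that $\Phi'f_\chi$ depends continuously on $\chi$, in the sense of locally uniform convergence on the universal cover.

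Finally, we will need the Faber polynomials $F_k$ of a continuum $K$ with exterior map $\psi$. They are defined by
\[
\frac{w\psi'(w)}{\psi(w)-z}=\sum_{k\geq0}F_k(z)w^{-k},
\]
and $\cpct(K)^kF_k$ is monic. Koebe's theorem gives $|\psi'(w)|(|w|-1)\leq4|\psi(w)-z|$ for $z\in K$. Cauchy's estimate on $|w|=1+1/k$ then gives
\begin{align}\label{faber}
\max_K|F_k|\leq16k,\qquad k\geq1.
\end{align}
We refer to \cite{GarnMar,Pom} for standard facts about harmonic measure and conformal maps, and to \cite{Ahlfors} for quasiconformal maps.

Section \ref{norms} contains the proofs of Theorems \ref{upper} and \ref{main}. Section \ref{strong} gives the asymptotics of the polynomials. Section \ref{boundary} examines the hypotheses on the boundary, and the appendix treats the thin cusp.

\section{Norms of the Bergman Polynomials}\label{norms}

We begin with the upper bound.

\begin{proof}[Proof of Theorem \ref{upper}]
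Define
\[
U(z)=\frac1\pi\int_G\frac{\overline{P_n(\zeta)}}{z-\zeta}\,dA(\zeta).
\]
This function is continuous on the sphere and holomorphic in $\Omega$. By orthogonality,
\[
U(z)=\pi^{-1}\|P_n\|_G^2\,z^{-N}+O(z^{-N-1}),\qquad z\to\infty.
\]
Therefore $h=\pi\|P_n\|_G^{-2}U\Phi^N$ is admissible for $\mcw_N$, and
\begin{align}\label{Ulow}
\int|U|^2d\omega\geq\pi^{-2}\|P_n\|_G^4\,\mcw_N.
\end{align}
The derivative $\partial U$ is the Beurling transform of $\overline{P_n}\mathbf{1}_G$. This transform is an isometry of $L^2(\bbC)$ \cite[Chapter V]{Ahlfors}, so
\begin{align}\label{isom}
\int_\Omega|U'|^2dA\leq\|P_n\|_G^2.
\end{align}

If $v$ is smooth on $\Omega$ and $t>0$ is small, then Green's formula gives
\[
\int_{\{g>t\}}\Delta v\,dA=-2\pi\frac{d}{dt}\int_{L_t}v\,d\omega_t.
\]
Put $M(t)=\int_{L_t}|U|^2d\omega_t$. Taking $v=|U\Phi^N|^2$, which is subharmonic, we find that $e^{2Nt}M(t)$ is non-increasing. Hence $-M'\geq2NM$. Taking $v=|U|^2$, we obtain
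\[
\int_{\{g>t\}}|U'|^2dA=-\frac\pi2M'(t)\geq\pi NM(t).
\]
Let $t\to0$ and use (\ref{Ulow}) and (\ref{isom}). The result is $\|P_n\|_G^2\geq\pi^{-1}N\|P_n\|_G^4\mcw_N$, as required.
\end{proof}

The lower bound requires three lemmas. When we work near one curve $\Gamma_j$, we drop the subscript from $\psi_j$, $\beta_j$, and $\lambda_j$. For a polynomial $Q$, we write
\[
\mcd_j=\int_{G_j}|Q'|^2dA,\qquad q(\theta)=Q(\psi(e^{i\theta})),\qquad\Delta_\tau q(\theta)=q(\theta+\tau)-q(\theta).
\]
We let $q_I$ be the mean of $q$ over the arc $I$ with respect to $d\beta$, and we put $q_t(\theta)=q_{I(\theta,t)}$. The first lemma adapts the usual chaining argument for functions of bounded mean oscillation.

\begin{lemma}\label{differences}
There is an absolute constant $C$ such that, for $t>0$ and $|\tau|\leq\pi$,
\begin{align}
\label{mean}\int_0^{2\pi}\frac{|q(\theta)-q_t(\theta)|^2}{\kappa(\theta)^2}\,d\theta&\leq Ct\,\mcd_j,\\
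\label{shift}\int_0^{2\pi}\frac{|\Delta_\tau q(\theta)|^2}{\kappa(\theta)^2\kappa(\theta+\tau)^2}\,d\theta&\leq C|\tau|\,\mcd_j.
\end{align}
\end{lemma}

\begin{proof}
Let $E(I)$ be the double integral in (\ref{douglas}), taken over $I\times I$. A given point lies in $I(\theta,t)$ for a set of $\theta$ of measure at most $2t$, so
\begin{align}\label{overlap}
\int_0^{2\pi}E(I(\theta,t))\,d\theta\leq8\pi t\,\mcd_j.
\end{align}
For $x,y\in I$ we have $|e^{i\beta(x)}-e^{i\beta(y)}|\leq\beta(I)$. Hence, if $I'\subseteq I$ and $\beta(I')\geq\beta(I)/2$, then
\[
|q_{I'}-q_I|^2\leq\frac{1}{\beta(I)\beta(I')}\int_I\int_{I'}|q(x)-q(y)|^2d\beta(x)\,d\beta(y)\leq2E(I).
\]
For arbitrary arcs $I'\subseteq I$, we insert intermediate arcs whose measures decrease by at most a factor of $2$ at each step. This gives
\begin{align}\label{chain}
|q_{I'}-q_I|\leq C\left(1+\log\frac{\beta(I)}{\beta(I')}\right)E(I)^{1/2}.
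\end{align}

Put $A_t(\theta)=\sum_{k\geq0}E(I(\theta,2^{-k}t))^{1/2}$. By (\ref{overlap}) and Minkowski's inequality, $\int A_t^2\,d\theta\leq Ct\mcd_j$. Since $q$ is continuous, we may sum (\ref{chain}) along the arcs $I(\theta,2^{-k}t)$ to obtain
\[
|q(\theta)-q_t(\theta)|\leq C\kappa(\theta)A_t(\theta).
\]
This proves (\ref{mean}).

Now take $t=|\tau|$. Then $I(\theta+\tau,t)\subseteq I(\theta,2t)\subseteq I(\theta+\tau,4t)$, so (\ref{chain}) gives
\[
|q_t(\theta+\tau)-q_{2t}(\theta)|\leq C\kappa(\theta+\tau)A_{2t}(\theta).
\]
Since $\kappa\geq1$, the last two estimates imply
\[
|\Delta_\tau q(\theta)|\leq C\kappa(\theta)\kappa(\theta+\tau)\bigl(A_{2t}(\theta)+A_t(\theta+\tau)\bigr),
\]
and (\ref{shift}) follows.
\end{proof}

Suppose that $\mcd_j\leq\pi N$. From (\ref{shift}), the inequality $\log^+x\leq x$, and the Cauchy--Schwarz inequality, we get
\begin{align}\label{unif}
\int_S\log^+|\Delta_\tau q|\,d\theta\leq2\sup_{|S'|\leq|S|}\int_{S'}\log\kappa\,d\theta+C\bigl(|S|\,N|\tau|\bigr)^{1/2}
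\end{align}
for every measurable $S\subseteq\bbT$. This is where (\ref{szego}) enters: it makes the functions $\log^+|\Delta_\tau q|$ uniformly integrable as long as $N|\tau|$ is bounded.

\begin{lemma}\label{normal}
Suppose that every $\Gamma_j$ is a Szeg\H{o} curve. Let $Q$ have degree at most $N$ and satisfy $\int_G|Q'|^2dA\leq\pi N$, and put $u=Q'/(\Phi^N)'$. On each compact subset of $\Omega$, the function $|u\Phi'|$ is bounded by a constant independent of $Q$ and of all large $N$.
\end{lemma}

\begin{proof}
Fix $j$ and define
\[
Z(\theta)=\int_{-\pi}^{\pi}\frac{N}{1+N^2\tau^2}\,\log^+|\Delta_\tau q(\theta)|\,d\tau.
\]
By (\ref{unif}) with $S=\bbT$, we have $\int_0^{2\pi}Z\,d\theta\leq C$.

Let $\psi(w)$ be a point of $L_{1/N}$ near $\Gamma_j$, and let $\theta=\arg w$. Then $|w|-1$ is comparable to $1/N$. The function
\[
\xi\mapsto\xi^{-N}\bigl(Q(\psi(\xi))-q(\theta)\bigr)
\]
is holomorphic in $|\xi|>1$, including infinity, and continuous up to the circle. The logarithm of its modulus is therefore at most the Poisson integral of its boundary values. If $|\xi-w|\leq(|w|-1)/2$, then $|\xi|^N\leq C$, and the Poisson kernel for $\xi$ at the point $e^{i(\theta+\tau)}$ is at most $CN/(1+N^2\tau^2)$. For such $\xi$ we conclude that
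\[
|Q(\psi(\xi))-q(\theta)|\leq Ce^{CZ(\theta)}.
\]
Cauchy's estimate gives $|(Q\circ\psi)'(w)|\leq CNe^{CZ(\theta)}$. On the other hand,
\[
|(\Phi^N\circ\psi)'(w)|=N|\Phi(\psi(w))|^N|\lambda(w)/w|\geq cN.
\]
Thus $\log^+|u(\psi(w))|\leq C+CZ(\theta)$. Integrating in $\theta$ and summing over $j$, we obtain
\[
\int_{L_{1/N}}\log^+|u|\,d\omega_{1/N}\leq C.
\]

Let $v$ be the harmonic function in $\{g>1/N\}$ with boundary values $\log^+|u|$. It is non-negative and $v(\infty)\leq C$, so Harnack's inequality bounds it on compact subsets of $\Omega$, uniformly in large $N$. Let $z_1,\ldots,z_p$ be the critical points of $g$, listed with multiplicity, and let $g(\cdot,z_i)$ be the Green function of $\Omega$ with pole at $z_i$. Then $\log|u|-\sum_ig(\cdot,z_i)$ is subharmonic in $\Omega$, so it is at most $v$. This bounds $|u\Phi'|$ away from the points $z_i$, and the maximum principle bounds it near them.
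\end{proof}

The third lemma is Szeg\H{o}'s inequality in a form that allows us to discard a small part of the boundary. It is a variant of the Khinchin--Ostrowski theorem.

\begin{lemma}\label{semi}
Let $H_N\geq0$ be continuous on $\{1\leq|w|<r_0\}$, with $\log H_N$ subharmonic in the interior. Suppose that $H_N\to H$ locally uniformly in the interior and that the functions $\log^+H_N$ are uniformly integrable on the unit circle. If $Y_N\subseteq\bbT$ and $|\bbT\setminus Y_N|\to0$, then
\[
\limsup_{r\to1^+}\int_0^{2\pi}H(re^{i\theta})^2d\theta\leq\liminf_{N\to\infty}\int_{Y_N}H_N(e^{i\theta})^2d\theta.
\]
\end{lemma}

\begin{proof}
Fix $r_1\in(1,r_0)$, and let $\sigma_w$ be harmonic measure for the annulus $1<|w|<r_1$. Let $b_N$ equal $H_N^2$ on $Y_N$ and on the outer circle, and let it equal $1$ on $\bbT\setminus Y_N$. For fixed $w$, the measure $\sigma_w$ has bounded density. Subharmonicity, uniform integrability, and Jensen's inequality therefore give
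\[
\log H_N(w)^2\leq\int\log b_N\,d\sigma_w+\int_{\bbT\setminus Y_N}\log^+H_N^2\,d\sigma_w\leq\log\int b_N\,d\sigma_w+o(1).
\]
Hence $H(w)^2\leq\liminf\int b_N\,d\sigma_w$. We integrate over $|w|=r$, using Fatou's lemma and rotation invariance. With $\vartheta=\log r/\log r_1$, this gives
\[
\int_0^{2\pi}H(re^{i\theta})^2d\theta\leq(1-\vartheta)\liminf_{N\to\infty}\int_{Y_N}H_N^2\,d\theta+\vartheta\int_0^{2\pi}H(r_1e^{i\theta})^2d\theta.
\]
Now let $r\to1$.
\end{proof}

\begin{proof}[Proof of Theorem \ref{main}]
For part (1), apply Lemma \ref{normal} with $Q'=\sqrt{\pi N}P_n/\|P_n\|_G$. Then $|u(\infty)|^2=\pi/(N\|P_n\|_G^2)$, so this quantity is bounded.

For part (2), let $Q$ be a primitive of $NP_n$, and put
\[
u_N=\frac{Q'}{(\Phi^N)'}=\frac{P_n}{\Phi^n\Phi'}.
\]
This function has character $\bar\chi_0^N$, and $u_N(\infty)=1$. By Theorem \ref{upper},
\[
\sum_j\mcd_j=N^2\|P_n\|_G^2\leq\pi N,
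\]
so Lemma \ref{normal} applies. Every sequence of degrees therefore has a subsequence along which $\chi_0^N$ converges to some $\chi$ and $u_N\Phi'$ converges locally uniformly on the universal cover of $\Omega$. Write the limit as $u\Phi'$. Then $u$ has character $\bar\chi$ and $u(\infty)=1$. All limits below are taken along this subsequence. We claim that $\|u\|<\infty$ and that
\begin{align}\label{claim}
\liminf_{N\to\infty}\frac{\mcd_j}{\pi N}\geq\int_{\Gamma_j}|u|^2d\omega,\qquad j=1,\ldots,m.
\end{align}
Fix $j$. We prove the claim in three steps.

\vspace{2mm}

\noindent\textit{Step 1: Slicing the area integral.} For an integer $l\geq1$, put $\delta=1/(l^2N)$. Let $X_{N,l}$ be the set of $\theta$ for which any two of the arcs
\[
[\theta+k\delta,\theta+(k+1)\delta],\qquad|k|\leq2l^3,
\]
have $\beta$-measures in ratio at most $1+1/l$. The ratio for two consecutive arcs is $\rho(\theta+k\delta,\delta)$. Since $\Gamma_j$ is symmetric in measure, $|\bbT\setminus X_{N,l}|\to0$ for each fixed $l$. We may therefore let $l=l_N\leq\sqrt N$ tend to infinity so slowly that $X_N=X_{N,l_N}$ satisfies $|\bbT\setminus X_N|\to0$. Put $t=1/(lN)=l\delta$.

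Let $\theta\in X_N$ and $|\tau|\leq l/N$. Write $I=I(\theta,t)$ and $I'=I(\theta+\tau,t)$, and let $J$ be the arc of length $|\tau|+2t$ that contains both. Each of these three arcs has length at least $2l\delta$, so their $\beta$-measures are proportional to their lengths up to a factor $1+O(1/l)$. By Jensen's inequality, the part of the double integral in (\ref{douglas}) over $I\times I'$ is at least
\[
|q_{I'}-q_I|^2\,\frac{\beta(I)\beta(I')}{\beta(J)^2}\geq(1-C/l)\,|\Delta_\tau q_t(\theta)|^2\frac{(2t)^2}{(|\tau|+2t)^2}.
\]
Now integrate in $\theta$ and $\tau$. A given pair $(x,y)$ lies in $I\times I'$ for a set of $(\theta,\tau)$ of measure at most $(2t)^2$. Substituting $\tau=s/N$, we obtain
\begin{align}\label{sliced}
\frac{4\pi\mcd_j}{N}\geq(1-C/l)\int_{-l}^{l}\frac{T_N(s)}{(|s|+2/l)^2}\,ds,\qquad T_N(s)=\int_{X_N}|\Delta_{s/N}q_t|^2d\theta.
\end{align}

\vspace{2mm}

\noindent\textit{Step 2: Estimating one slice.} Fix $s\neq0$. Let $Y_N$ be the set of $\theta\in X_N$ for which $\kappa(\theta)$ and $\kappa(\theta+s/N)$ are both at most $l^{1/4}$. Since $\kappa$ is finite almost everywhere, $|\bbT\setminus Y_N|\to0$. By (\ref{mean}),
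\[
\int_{Y_N}|\Delta_{s/N}q-\Delta_{s/N}q_t|^2d\theta\leq Cl^{1/2}t\,\mcd_j\leq Cl^{-1/2}\to0.
\]
Consequently,
\begin{align}\label{smooth}
\liminf_{N\to\infty}T_N(s)\geq\liminf_{N\to\infty}\int_{Y_N}|\Delta_{s/N}q|^2d\theta.
\end{align}
Define
\[
H_N(w)=\left|\frac{Q(\psi(we^{is/N}))-Q(\psi(w))}{\Phi(\psi(w))^N}\right|,\qquad1\leq|w|<r_0.
\]
The logarithm of this function is subharmonic. On the unit circle $H_N=|\Delta_{s/N}q|$, so $\log^+H_N$ is uniformly integrable there by (\ref{unif}). Since $dQ=u_N\,d(\Phi^N)$, we have for $|w|>1$
\[
H_N(w)=\left|\int_0^su_N(\psi(we^{ix/N}))\,i\lambda(we^{ix/N})\exp\left(i\int_0^x\lambda(we^{iy/N})\,dy\right)dx\right|.
\]
Thus $H_N$ converges locally uniformly to $|u(\psi(w))|\,|e^{is\lambda(w)}-1|$. Lemma \ref{semi} and (\ref{smooth}) now give
\begin{align}\label{slice}
\liminf_{N\to\infty}T_N(s)\geq\limsup_{r\to1^+}\int_0^{2\pi}|u(\psi(re^{i\theta}))|^2\,|e^{is\lambda(re^{i\theta})}-1|^2d\theta.
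\end{align}

\vspace{2mm}

\noindent\textit{Step 3: Integrating the slices.} The left side of (\ref{sliced}) is bounded. By Fatou's lemma, the left side of (\ref{slice}) is therefore finite for almost every $s$. If $s\neq0$ is small, then $e^{is\lambda}-1$ is bounded away from zero near the unit circle. Hence $u\circ\psi$ has bounded $L^2$ means. As this holds for every $j$, we have $\|u\|<\infty$. The right side of (\ref{slice}) can then be evaluated on the unit circle, where $\lambda>0$. Fatou's lemma in (\ref{sliced}), together with (\ref{moment}), gives
\[
\liminf_{N\to\infty}\frac{4\pi\mcd_j}{N}\geq\int_0^{2\pi}|u\circ\psi|^2\int_{\bbR}\frac{|e^{is\lambda}-1|^2}{s^2}\,ds\,d\theta=2\pi\int_0^{2\pi}|u\circ\psi|^2\lambda\,d\theta.
\]
Since $\lambda\,d\theta=2\pi\,d\omega$, this is (\ref{claim}).

\vspace{2mm}

To finish, we sum (\ref{claim}) over $j$ and use (\ref{dual}), Theorem \ref{upper}, and the continuity of $\mcw$:
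\begin{align}\label{squeeze}
\liminf_{N\to\infty}\frac N\pi\|P_n\|_G^2\geq\|u\|^2\geq\mcv(\chi)\geq\frac1{\mcw(\chi)}\geq\limsup_{N\to\infty}\frac N\pi\|P_n\|_G^2.
\end{align}
Equality holds throughout, which gives (\ref{formula}) along the subsequence. Every sequence of degrees has such a subsequence, so (\ref{formula}) holds.
\end{proof}

\section{Strong Asymptotics for Bergman Polynomials}\label{strong}

As in \cite{Simanek}, equality in the norm estimate determines the polynomials outside $\barg$. Let $f_N$ be the minimizer for $\mcv(\chi_0^N)$. The functions $P_n/\Phi^n$ and $\Phi'f_N$ have the same character, so the modulus of their difference is single valued.

\begin{theorem}\label{strongthm}
If every $\Gamma_j$ is a Szeg\H{o} curve and is symmetric in measure, then
\[
\left|\frac{P_n(z)}{\cpct(\barg)^N\Phi(z)^n}-\Phi'(z)f_N(z)\right|\to0
\]
uniformly on compact subsets of $\Omega$.
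\end{theorem}

\begin{proof}
Consider a subsequence as in the proof of Theorem \ref{main}. Equality in (\ref{squeeze}) gives $\|u\|^2=\mcv(\chi)$, so $u=f_\chi$ by uniqueness of the minimizer. Thus $P_n/\Phi^n=u_N\Phi'$ converges to $\Phi'f_\chi$. Since the minimizer depends continuously on the character, $\Phi'f_N$ has the same limit. Every sequence of degrees has such a subsequence, and the theorem follows.
\end{proof}

Combining this with (\ref{formula}) gives the behavior of the orthonormal polynomials.

\begin{corollary}
Under the hypotheses of Theorem \ref{strongthm}, we have
\[
\frac{P_n(z)}{\|P_n\|_G}=\sqrt{\frac{N\mcw_N}{\pi}}\;\Phi(z)^n\bigl(\Phi'(z)f_N(z)+o(1)\bigr)
\]
uniformly on compact subsets of $\Omega$. If $m=1$, then $\mcw_N=1$ and $f_N\equiv1$, so both conclusions of Theorem \ref{carleman} hold.
\end{corollary}

\section{Conditions on the Boundary}\label{boundary}

In this section we consider one curve $\Gamma$ at a time and omit all subscripts. We first verify the third example of Section \ref{background}.

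\begin{proposition}\label{entropy}
If $\beta'>0$ almost everywhere and (\ref{loglog}) holds, then $\Gamma$ is a Szeg\H{o} curve and is symmetric in measure.
\end{proposition}

\begin{proof}
We have $\rho(\theta,t)\to1$ at every point where $0<\beta'(\theta)<\infty$, so $\Gamma$ is symmetric in measure.

Let $M^+(\theta)$ and $M^-(\theta)$ be the supremum and infimum of $\beta(I)/|I|$ over arcs $I$ centered at $\theta$. Then $\kappa\leq1+\log(2M^+/M^-)$, so
\[
\log\kappa\leq C+\log^+\log^+M^++\log^+\log^+(1/M^-).
\]
The Hardy--Littlewood maximal theorem gives $|\{M^+>y\}|\leq C/y$, so the second term is integrable. If $M^-(\theta)<1/(2y)$, then the set $\{\beta'<1/y\}$ fills more than half of some arc centered at $\theta$. Applying the maximal theorem to the indicator of this set, we get
\[
|\{1/M^->2y\}|\leq C\,|\{1/\beta'>y\}|,\qquad y>0.
\]
Hence the third term is integrable by (\ref{loglog}).
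\end{proof}

There is a simple geometric way to check (\ref{loglog}). For $\zeta\in\Gamma$, consider the disks that can be moved inside $G$ from a position centered at the base point $a$ to a position touching $\Gamma$ at $\zeta$. Let $r(\zeta)$ be the supremum of their radii. By a \textit{piecewise analytic} curve we mean a finite union of images of $[0,1]$ under maps that are analytic near $[0,1]$.

\begin{corollary}\label{cusps}
Let $\Gamma$ be a rectifiable Jordan curve that is of class $C^2$ off a finite set. At each smooth point $\zeta=\psi(e^{i\theta})$,
\begin{align}\label{rolling}
\log^+\log^+\frac1{\beta'(\theta)}\leq C+2\log^+\frac1{r(\zeta)}.
\end{align}
In particular, every piecewise analytic Jordan curve satisfies (\ref{loglog}).
\end{corollary}

\begin{proof}
At a smooth point, $\beta'$ is the quotient of the densities of interior and exterior harmonic measure with respect to arc length. Take an admissible disk that touches $\Gamma$ at $\zeta$, with center $b$ and radius $r$. The exterior Green function of $\Gamma$ is at most $\log(|z-b|/r)$, so the exterior density at $\zeta$ is at most $1/(2\pi r)$. The Green function of $G$ with pole at $b$ is at least $\log(r/|z-b|)$, so the density at $\zeta$ of harmonic measure from $b$ is at least $1/(2\pi r)$.

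The path of centers from $a$ to $b$ stays at distance at least $r$ from $\Gamma$, and it meets at most $C/r^2$ squares of a grid of mesh $r/4$. By Harnack's inequality, harmonic measure from $a$ is at least $e^{-C/r^2}$ times harmonic measure from $b$. Thus $\beta'(\theta)\geq e^{-C/r^2}$, which proves (\ref{rolling}).

Now let $\Gamma$ be piecewise analytic, and let $V$ be its finite set of singular points. The two arcs that meet at a point of $V$ have Puiseux expansions there. Their curvature therefore grows, and their separation decays, at most like a power of the distance to that point. Hence $r(\zeta)\geq c\operatorname{dist}(\zeta,V)^k$ for some $k$. The logarithmic potential of the equilibrium measure of $\Gamma$ is finite at each point of $V$, so the right side of (\ref{rolling}) is integrable.
\end{proof}

Our next result shows that symmetry in measure is the exact condition among quasidisks. Its link between (\ref{carl}) and the Grunsky coefficients is the one used in \cite{BS,Sty}.

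\begin{theorem}\label{iff}
A quasidisk $G$ satisfies (\ref{carl}) if and only if its boundary is symmetric in measure.
\end{theorem}

\begin{proof}
Sufficiency follows from Theorem \ref{main}. Assume (\ref{carl}), and normalize $\psi'(\infty)=1$. Write $F_k(\psi(w))=w^k+R_k(w)$, where $R_k$ is holomorphic in $|w|>1$ and vanishes at infinity. Put $D(R)=\int_{|w|>1}|R'|^2dA$. The area theorem gives
\[
\int_G|F_k'|^2dA\leq\pi k-D(R_k).
\]
Since $F_k'/k$ is monic, the extremal property and (\ref{carl}) imply that $\varepsilon_k=D(R_k)/(\pi k)\to0$.

For $b=(1-t)e^{i\theta}$, consider the disk automorphism
\[
A_b(w)=\frac{w-b}{1-\bar bw}=-b+(1-|b|^2)\sum_{k\geq1}\bar b^{\,k-1}w^k.
\]
Substitute $w^k=F_k\circ\psi-R_k$. By (\ref{faber}), the resulting series converge uniformly on the unit circle, and there
\[
A_b=V_b\circ\psi-S_b,\qquad S_b=(1-|b|^2)\sum_{k\geq1}\bar b^{\,k-1}R_k,
\]
where $V_b$ is holomorphic in $G$ and continuous on $\barg$. By Parseval's identity,
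\[
\frac1{2\pi}\int_0^{2\pi}D(S_b)\,d\theta=\pi(1-|b|^2)^2\sum_{k\geq1}k|b|^{2k-2}\varepsilon_k\to0\qquad\mbox{as }t\to0.
\]

Suppose that $\Gamma$ is not symmetric in measure. By Chebyshev's inequality, there is then a sequence of points $b=(1-t)e^{i\theta}$ with $t\to0$ along which $D(S_b)\to0$ while $\rho(\theta,t)$ stays away from $1$. Let $W=\varphi\circ\psi$ be the welding homeomorphism of the circle. Choose disk automorphisms $M_b$ so that
\[
T_b=A_b\circ W^{-1}\circ M_b
\]
fixes $1$, $i$, and $-1$. The maps $T_b$ extend to quasiconformal maps of the disk with a common dilatation bound. Along a subsequence, they and their inverses therefore converge uniformly to a homeomorphism $T$ and its inverse. We have
\[
T_b=V_b\circ\varphi^{-1}\circ M_b-S_b\circ W^{-1}\circ M_b.
\]
The first term has no Fourier coefficients of negative index. The harmonic extension of the second term has Dirichlet integral at most $CD(S_b)$, because Dirichlet integrals are quasi-invariant under quasiconformal maps. Hence $T$ has no Fourier coefficients of negative index. It is therefore a Blaschke product of degree one, and so it is the identity.

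Let $w_1,w_2,w_3,w_4$ be the points $e^{i(\theta-t)}$, $e^{i\theta}$, $e^{i(\theta+t)}$, $-e^{i\theta}$. Their images under $A_b$ are $e^{i\theta}(-i+o(1))$, $e^{i\theta}$, $e^{i\theta}(i+o(1))$, $-e^{i\theta}$, so these images are uniformly separated. Since $T_b^{-1}$ tends to the identity, the cross-ratio
\[
\left|\frac{(w_3-w_2)(w_1-w_4)}{(w_2-w_1)(w_3-w_4)}\right|=1
\]
changes by $o(1)$ when $W$ is applied to the four points. But the cross-ratio of the points $W(w_i)$ is $\rho(\theta,t)(1+o(1))$. This is a contradiction.
\end{proof}

\noindent\textit{Remark.} We do not have a necessary and sufficient condition that covers all Jordan regions. The appendix shows that symmetry in measure alone is not enough.

\section{Appendix}\label{appendix}

\subsection{A thin cusp}

For $\alpha>0$, put $\vartheta(x)=\exp(-x^{-\alpha})$ and
\[
G=\{x+iy:\ 0<x<1,\ |y|<\vartheta(x)\}.
\]
The boundary consists of three $C^\infty$ arcs. In particular, it is rectifiable and hence symmetric in measure.

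\begin{proposition}\label{thin}
The function $(\log^+\log^+(1/\beta'))^p$ is integrable whenever $0<p<1/(2\alpha)$. In particular, (\ref{carl}) holds if $\alpha<1/2$. If $\alpha>1/2$, then there is an $\eta>0$ such that
\[
\|P_n\|_G^2\leq e^{-n^\eta}\cpct(\barg)^{2n}
\]
for all large $n$, so (\ref{carl}) fails.
\end{proposition}

\begin{proof}
Near the origin, the graph of $\vartheta$ has small slope and bounded curvature, so $r(\zeta)\geq c\,\vartheta(\operatorname{Re}\zeta)$. Near the other two corners, $r(\zeta)$ is at least a multiple of the distance to the corner. Beurling's estimate gives $\omega(\{|z-z_0|\leq x\})\leq C\sqrt x$ for every $z_0$. The first assertion now follows from (\ref{rolling}). The second follows from Proposition \ref{entropy} and Theorem \ref{main}.

Let $\alpha>1/2$. For small $\delta>0$, let $K_\delta=\barg\cap\{x\geq\delta\}$, and let $g_\delta\geq g$ be the Green function of its complement. Comparison with the segments $[0,1]$ and $[\delta,1]$ gives
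\begin{align}\label{green}
g(z)\leq C|z|^{1/2}\quad(|z|\leq1),\qquad g_\delta(z)\leq C\sqrt\delta\quad(|z|\leq2\delta).
\end{align}
We first show that
\begin{align}\label{capdrop}
\cpct(K_\delta)\leq e^{-c\delta}\cpct(\barg).
\end{align}

Let $\mathcal C$ be the image of the disk $|\xi-\epsilon|<\epsilon$ under the map $\xi\mapsto-\xi^2$, which is univalent there. Points of $\mathcal C$ with $x>0$ satisfy $|y|\geq x^{3/2}/(2\epsilon)$. We may therefore fix $\epsilon$ so that $\mathcal C$ misses the set $\{x\geq0,\ |y|\leq\vartheta(4x)\}$, where $\vartheta(0)=0$. Then $\mathcal C$ misses $\barg$, and $\mathcal C+3\delta/4$ misses $K_\delta$. By Harnack's inequality in the disk, every positive harmonic function $v$ on $\mathcal C$ satisfies
\begin{align}\label{harnack}
c\sqrt x\leq\frac{v(-x)}{v(-\epsilon^2)}\leq\frac C{\sqrt x},\qquad0<x<\epsilon^2.
\end{align}
Apply the left inequality to $g_\delta(\cdot+3\delta/4)$, whose value at $-\epsilon^2$ is bounded below because $g_\delta\geq g$. We get $g_\delta(-\gamma\delta)\geq c\sqrt\delta$, uniformly for $0<\gamma<1$. By (\ref{green}), we can fix $\gamma$ so small that $v=g_\delta-g$ satisfies $v(-\gamma\delta)\geq c\sqrt\delta$. The right inequality in (\ref{harnack}) then gives $v(-\epsilon^2)\geq c\delta$. Since $v$ is positive and harmonic in $\Omega$, Harnack's inequality gives $v(\infty)\geq c\delta$. This is (\ref{capdrop}).

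Now use the monic Faber polynomial of $K_\delta$ as a trial polynomial. By (\ref{faber}), its modulus on $K_\delta$ is at most $16n\cpct(K_\delta)^n$. By (\ref{green}) and the Bernstein--Walsh inequality, this bound increases by at most a factor $e^{Cn\sqrt\delta}$ on $G\setminus K_\delta$, a set of area at most $2\vartheta(\delta)$. Hence
\[
\|P_n\|_G^2\leq Cn^2e^{-cn\delta}\left(1+e^{Cn\sqrt\delta-\delta^{-\alpha}}\right)\cpct(\barg)^{2n}.
\]
Take $\delta=n^{-b}$ with $(\alpha+1/2)^{-1}<b<1$. The factor in parentheses is then bounded, and the conclusion holds for any $\eta\in(0,1-b)$.
\end{proof}

Given $p<1$, choose $\alpha$ with $1/2<\alpha<1/(2p)$. The resulting region violates (\ref{carl}), although the $p$th power of the integrand in (\ref{loglog}) is integrable. We have not treated the borderline case $\alpha=1/2$.

\begin{thebibliography}{99}

\bibitem{Ahlfors} L. V. Ahlfors, {\em Lectures on Quasiconformal Mappings}, second edition, American Mathematical Society, Providence, RI, 2006.

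\bibitem{BS} B. Beckermann and N. Stylianopoulos, {\em Bergman orthogonal polynomials and the Grunsky matrix}, Constr. Approx. 47 (2018), 211--235.

\bibitem{Carleman} T. Carleman, {\em \"{U}ber die Approximation analytischer Funktionen durch lineare Aggregate von vorgegebenen Potenzen}, Ark. Mat. Astr. Fys. 17 (1923), no. 9.

\bibitem{Douglas} J. Douglas, {\em Solution of the problem of Plateau}, Trans. Amer. Math. Soc. 33 (1931), 263--321.

\bibitem{Duren} P. Duren, {\em Theory of $H^p$ Spaces}, Academic Press, New York, 1970.

\bibitem{GS} F. Gardiner and D. Sullivan, {\em Symmetric structures on a closed curve}, Amer. J. Math. 114 (1992), 683--736.

\bibitem{GarnMar} J. Garnett and D. Marshall, {\em Harmonic Measure}, Cambridge University Press, Cambridge, 2005.

\bibitem{GPSS} B. Gustafsson, M. Putinar, E. B. Saff, and N. Stylianopoulos, {\em Bergman polynomials on an archipelago: estimates, zeros and shape reconstruction}, Adv. Math. 222 (2009), 1405--1460.

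\bibitem{MRW} E. Mi\~{n}a-D\'{i}az, O. Rubin, and A. Wennman, {\em Norms of Chebyshev and Faber polynomials on curves with corners and cusps}, arXiv:2509.22588.

\bibitem{Pom} Ch. Pommerenke, {\em Boundary Behaviour of Conformal Maps}, Springer, Berlin, 1992.

\bibitem{Simanek} B. Simanek, {\em Asymptotic properties of extremal polynomials corresponding to measures supported on analytic regions}, arXiv:1111.3447.

\bibitem{Sty} N. Stylianopoulos, {\em Strong asymptotics for Bergman polynomials over domains with corners and applications}, Constr. Approx. 38 (2013), 59--100.

\bibitem{Suetin} P. K. Suetin, {\em Polynomials Orthogonal over a Region and Bieberbach Polynomials}, American Mathematical Society, Providence, RI, 1974.

\bibitem{Widom} H. Widom, {\em Extremal polynomials associated with a system of curves in the complex plane}, Adv. Math. 3 (1969), 127--232.

\end{thebibliography}

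\end{document}
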